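\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Optimal Five-Dimensional Skyline Computation\\ and Faster Skylines in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The skyline of a finite set in $\mathbb{R}^d$ consists of the points that no other point matches or exceeds in every coordinate. Since 1975, worst case bounds for computing it have grown by a logarithmic factor per dimension. The best of them, $O(n\lg^{d-3}n)$ for $d\ge4$, was known to be optimal only for $d=4$. We give a deterministic linear space algorithm that takes optimal $O(n\lg n)$ time for $d=5$, and $O(n\lg^{d/2-2+\varepsilon}n)$ time for all constants $d\ge6$ and $\varepsilon>0$. It runs on a RAM with $\Theta(\lg n)$-bit words. The same method shows that a dominance graph in $\mathbb{R}^d$ without a fixed biclique has $O(n\lg^{d/2-1+\varepsilon}n)$ edges. The exponent $d/2-1$ is best possible for every even $d$.
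\end{abstract}

\section{Introduction}

For $p,q\in\mathbb{R}^d$, say that $p$ \emph{dominates} $q$ if $p_j\ge q_j$ in every coordinate $j$. The \emph{skyline}, or set of maxima, of a finite set $P$ consists of the points of $P$ that are dominated by no other point of $P$.

We study the time needed to compute the skyline of $n$ points when $d$ is a constant. The answer is known to be $\Theta(n\lg n)$ for $2\le d\le4$, and has been open for all larger $d$. We settle the case $d=5$, and show that beyond it a logarithmic factor for every second dimension suffices. We work on a unit cost RAM with $\Theta(\lg n)$-bit words, where the input coordinates are accessed only through comparisons.

\subsection{Previous Work}

Kung, Luccio and Preparata~\cite{KLP} proved that $\Omega(n\lg n)$ comparisons are needed for $d\ge2$. They matched this for $d=2,3$ and obtained $O(n\lg^{d-2}n)$ time for larger $d$, by a method that became a standard example of multidimensional divide-and-conquer~\cite{Bentley}. Gabow, Bentley and Tarjan~\cite{GBT} lowered the bound to $O(n\lg^{d-3}n\lg\lg n)$ for $d\ge4$. Chan, Larsen and P\u{a}tra\c{s}cu~\cite{CLP} removed the $\lg\lg n$ factor using randomization and word operations. Their algorithm for the related problem of reporting all dominating pairs was later derandomized~\cite{ACT}.

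To our knowledge, the expected time $O(n\lg^{d-3}n)$ of~\cite{CLP} is the best previous bound for every $d\ge4$. Each of these improvements speeds up a low-dimensional base case and then pays $\lg n$ for each further coordinate. See Table~\ref{tab:results}.

\begin{table}[t]
\centering
\caption{Time bounds for skyline computation.}
\label{tab:results}
\vspace{1ex}
\begin{tabular}{cccl}
$d=5$ & $d=6$ & $d\ge6$ & Reference\\
\hline
$n\lg^3n$ & $n\lg^4n$ & $n\lg^{d-2}n$ & \cite{KLP}\\
$n\lg^2n\lg\lg n$ & $n\lg^3n\lg\lg n$ & $n\lg^{d-3}n\lg\lg n$ & \cite{GBT}\\
$n\lg^2n$ & $n\lg^3n$ & $n\lg^{d-3}n$ & \cite{CLP} (expected)\\
$n\lg n$ & $n\lg^{1+\varepsilon}n$ & $n\lg^{d/2-2+\varepsilon}n$ & \textbf{New}\\
\hline
\end{tabular}
\end{table}

\paragraph{Dominance Graphs.}
Write $p\prec q$ if $p_j<q_j$ for all $j$. The \emph{dominance graph} of a list of red and blue points joins each red $p$ to each blue $q$ with $p\prec q$. Zarankiewicz's problem asks how many edges such a graph can have if it contains no $K_{k,k}$. For constant $k$, the known upper bounds have the form $n\lg^{d\pm O(1)}n$~\cite{BCSTT,CH}. A construction of Chazelle~\cite{Chazelle} gives the lower bound $\Omega(n(\lg n/\lg\lg n)^{\lfloor d/2\rfloor-1})$.

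\subsection{Our Results}

Sections~\ref{sec:containers} and~\ref{sec:algorithm} prove our main result.

\begin{theorem}\label{thm:main}
Let $d\ge5$ and $\varepsilon>0$ be constants. The skyline of $n$ points in $\mathbb{R}^d$ can be computed deterministically, using $O(n)$ words, in time $O(n\lg n)$ if $d=5$ and in time $O(n\lg^{d/2-2+\varepsilon}n)$ if $d\ge6$.
\end{theorem}

The bound for $d=5$ is optimal by~\cite{KLP}. We do not claim optimality for $d\ge6$, and the hidden constants are very large. In Section~\ref{sec:graphs} we adapt the algorithm to obtain a combinatorial bound.

\begin{theorem}\label{thm:graphs}
Let $d,k\ge2$ and $\varepsilon>0$ be constants. A $K_{k,k}$-free dominance graph of $n$ points in $\mathbb{R}^d$ has $O(n\lg^{d/2-1+\varepsilon}n)$ edges.
\end{theorem}

Our approach is related to the work of Brodal and Larsen~\cite{BL} on planar skyline counting. Following P\u{a}tra\c{s}cu~\cite{Patrascu}, they consider rectangles obtained by fixing a digit prefix of each coordinate. Their key lemma says that the skyline of the rectangle corners below a query point picks out exactly one rectangle of each shape, and they deduce a lower bound. We use a loosely analogous sparsity of skylines among prefix boxes for an upper bound. Among the boxes of one shape, few in each axis-parallel row can matter, so some coordinate of a relevant box is almost determined by the others. The main new step, Lemma~\ref{lem:container}, uses this to merge the relevant boxes into few small subproblems. As in the data structure of~\cite{BL}, the points are then rank-reduced to a few bits each and processed with a global table.

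Several other ingredients have precedents. The peeling argument of Lemma~\ref{lem:peel} is known from projection inequalities for antichains~\cite{EMPR}. Recursion on polynomial-size grids is familiar from range searching~\cite{ABR}, and word packing was used for offline problems in~\cite{CP,CLP}. Halving an exponent by taking the shorter of two complementary descriptions is in the spirit of Seidel's proof of the upper bound theorem~\cite{Seidel}.

\subsection{Preliminaries}

\paragraph{Instances.}
Let $[n]=\{0,\dots,n-1\}$. An \emph{instance} of size $n$ is a list of $n$ points in $[n]^d$, each red or blue. Repeated points are counted separately. A \emph{witness} for a blue point $q$ is a red point $p\prec q$, and the task is to find the blue points that have a witness. Any list of colored points becomes an instance by \emph{rank reduction}: replace each coordinate value by the number of distinct smaller values in that coordinate. This preserves $\prec$.

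Given a set $P$, sort it by decreasing $j$th coordinate, breaking ties by decreasing lexicographic order. Do this for every $j$, and use the positions as new coordinates. For distinct points, $p$ dominated $q$ before the change exactly when $p\prec q$ after it. Taking a red and a blue copy of each point thus reduces the skyline problem to an instance of size $2n$, in $O(n\lg n)$ time.

\paragraph{Table Lookup.}
We account for all word packing at once by running our algorithm on a multitape Turing machine. Such a machine merge sorts $O(m)$ records of $O(\lg m)$ bits in $O(m\lg^2m)$ steps.

\begin{lemma}[cf.~\cite{HPV}]\label{lem:tm}
Fix a deterministic multitape Turing machine. After $O(n)$ preprocessing time, a RAM can simulate $T\le n^{O(1)}$ of its steps in $O(1+T/\lg n)$ time, storing $\Theta(\lg n)$ tape symbols per word.
\end{lemma}

\begin{proof}
Cut the tapes into blocks of $s=\lceil\delta\lg n\rceil$ symbols. The next $s$ steps involve only the state, the offsets of the heads within their blocks, and three blocks around each head. For a small constant $\delta>0$ there are $O(\sqrt n)$ such configurations. We tabulate the outcome of each.
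\end{proof}

\section{Cells and Containers}\label{sec:containers}

This section contains the combinatorial core of the algorithm. Fix $d\ge2$, an integer $t\ge2$, and an instance of size $n\ge2$. Until Section~\ref{sec:time}, constants in the $O$-notation depend only on $d$, and in particular not on $t$.

\paragraph{Cells and Profiles.}
Let $\sigma$ be the least power of two with $\sigma^t\ge n$, and let $K=\sigma^{2d+1}$. Write every coordinate with $t$ digits in base $\sigma$. A \emph{shape} is a vector $y\in[t]^d$, and its entries are called \emph{levels}. Shapes are compared coordinatewise, and $\vee$ and $\wedge$ denote coordinatewise maximum and minimum. We write $y[j\gets\lambda]$ for $y$ with its $j$th entry replaced by $\lambda$.

The \emph{cell} of shape $y$ containing a point $x$ consists of the points of the instance that agree with $x$ on the first $y_j$ digits of coordinate $j$, for all $j$. Cells of different shapes are regarded as different, so each point lies in $t^d$ cells. If $C$ has shape $L$ and $y\le L$, then $C_y$ denotes the cell of shape $y$ containing $C$.

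The \emph{profile} of $x$ is the function
\[
\psi_x(y)=\log_K\bigl(\text{number of points in the cell of shape $y$ containing $x$}\bigr).
\]
It is non-increasing and has values in $[0,t]$. On the shapes $y\le L$, all points of $C$ have the same profile $\psi(y)=\log_K|C_y|$. We call $C$ \emph{regular} if the following conditions hold, with all shapes restricted to be at most $L$.
\begin{description}
\item[(R1)] $\psi(L)\le1$.
\item[(R2)] $\psi(y)\le\psi(y[j\gets y_j+1])+1$ for all $y$ and $j$ with $y_j<L_j$.
\item[(R3)] $\psi(y)+\psi(z)\le\psi(y\wedge z)+\psi(y\vee z)+1$ for all $y,z$.
\item[(R4)] For every non-empty $R\subseteq\{1,\dots,d\}$ and every $y$ that agrees with $L$ outside $R$, some $j\in R$ satisfies $\psi(y[j\gets0])\le\psi(y)+1$.
\end{description}
Condition (R3) is a pointwise form of the submodularity of entropy. Condition (R4) says that some coordinate is almost determined by the others. Section~\ref{sec:algorithm} shows that few of the cells that matter are irregular.

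\begin{lemma}\label{lem:container}
To each regular cell $C$ of shape $L$ one can assign a shape $b(C)\le L$, determined by $L$ and by the profile on the shapes $y\le L$, such that
\begin{enumerate}
\item[(a)] $\psi(b(C))=O(1)$, and
\item[(b)] for every point $x$, the regular cells containing $x$ are assigned $O(t^{d/2-1}\lg^{3d}t)$ distinct shapes.
\end{enumerate}
\end{lemma}

We call $C_{b(C)}$ the \emph{container} of $C$. The rest of the section proves the lemma. We construct two candidates for $b(C)$. The first is the end of a walk through the shapes, and it is easy to describe if certain stretches of the walk are short. The second is found by guessing a level inside each stretch, and it is easy to describe if the stretches are long. For some $U$, the two candidates will have about $U$ and $t^{d-2}/U$ possible descriptions.

Fix a regular cell of shape $L$. All shapes in the construction are at most $L$. If $y\le z$ and $y\le w$, then $y\le w\wedge z$, so (R3) gives
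\begin{equation}\label{eq:sub}
\psi(w)-\psi(w\vee z)\le\psi(y)-\psi(z)+1.
\end{equation}

\paragraph{The Walk.}
A \emph{hop} from $y$ in direction $j$ moves to $y[j\gets\lambda]$, where $\lambda\le L_j$ is the least level with $\psi(y)-\psi(y[j\gets\lambda])\ge2$. By (R2), a hop decreases $\psi$ by less than $3$. If no such level exists, then $j$ is \emph{exhausted} at $y$.

The walk starts at $a^0=(0,\dots,0)$ and has $d-1$ phases. Phase $i$ starts at $a^{i-1}$ with a set $R_i$ of $d-i+1$ \emph{free} coordinates, where $R_1=\{1,\dots,d\}$. The other coordinates are \emph{frozen}. At the current shape $y$, the \emph{pivot} is the least $j\in R_i$ with
\begin{equation}\label{eq:pivot}
\psi(y[j\gets a^{i-1}_j])\le\psi(y)+3d.
\end{equation}
If the pivot is not exhausted, we hop in its direction. Otherwise the phase ends: we call the pivot $j_i$, and put $a^i=y$ and $R_{i+1}=R_i\setminus\{j_i\}$. Every phase is finite because $\psi\ge0$.

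\begin{lemma}\label{lem:walk}
The pivot always exists, and $\psi(a^{d-1})\le3d$. Moreover, every shape $y$ visited in phase $i$ satisfies $\psi(y[j\gets a^{i-1}_j])\le\psi(y)+3d+4$ for all $j\in R_i$.
\end{lemma}

\begin{proof}
Suppose $i-1$ phases are complete, where $1\le i\le d$. Let $\bar w$ denote $w$ with each frozen coordinate raised to its level in $L$. For $f<i$, coordinate $j_f$ was exhausted at $a^f$. By \eqref{eq:sub}, raising it at any shape $w\ge a^f$ decreases $\psi$ by less than $3$. Hence
\begin{equation}\label{eq:frozen}
\psi(w)\le\psi(\bar w)+3(i-1)\qquad\text{for all }w\ge a^{i-1}.
\end{equation}
Let $y$ be visited in phase $i$, and let $j\in R_i$ be given by (R4) for $\bar y$. Then
\[
\psi(y[j\gets a^{i-1}_j])\le\psi(\bar y[j\gets0])+3(i-1)\le\psi(\bar y)+1+3(i-1)\le\psi(y)+3d,
\]
so a pivot exists.

After the last phase a single coordinate $j$ is free. Conditions (R4) and (R1) give $\psi(L[j\gets0])\le2$, and \eqref{eq:frozen} gives $\psi(a^{d-1})\le2+3(d-1)$.

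The final claim is trivial if phase $i$ reaches $y$ without hopping in direction $j$. Otherwise let $z$ be the shape just after the last such hop, so that $z\le y$ and $z_j=y_j$. Inequality \eqref{eq:pivot} held before that hop, so $\psi(z[j\gets a^{i-1}_j])-\psi(z)\le3d+3$. Now apply \eqref{eq:sub} to this pair of shapes, with $w=y[j\gets a^{i-1}_j]$.
\end{proof}

For $0\le i\le d-1$, let $r_i$ be the least number in $\{1,2,4,\dots\}$ with $\psi(a^i)\le r_i$. Then $2t\ge r_0\ge\dots\ge r_{d-1}$ and $r_{d-1}=O(1)$. For each phase $i$ we also define:
\begin{itemize}
\item $m^i$, the first shape of the phase with $\psi(m^i)\le r_i$ (possibly $m^i=a^{i-1}$);
\item $g_i$, the number of hops in direction $j_i$ between $m^i$ and $a^i$;
\item $u_i$, the largest power of two that is at most $\max\{1,g_i\}$.
\end{itemize}
We have $g_i<2u_i$. Since $g_i\le r_i/2$, we also have $u_i\le r_i$.

\paragraph{Rounding a Level.}
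Consider a shape $c$, a coordinate $j$, a level $\nu$ with $c_j\le\nu\le L_j$, and an integer $u\ge1$. Put
\[
s=\bigl\lfloor(\psi(c)-\psi(c[j\gets\nu]))/u\bigr\rfloor,
\]
and let $\lambda\ge c_j$ be the least level with $\psi(c)-\psi(c[j\gets\lambda])\ge su$. We say that $\lambda$ is $\nu$ \emph{rounded over $c$ with unit $u$}, and we call $s$ its \emph{index}. Note that $c_j\le\lambda\le\nu$ and $0\le s\le\psi(c)/u$. Given the index, one can find $\lambda$ without knowing $\nu$.

\begin{lemma}\label{lem:round}
The rounded level $\lambda$ has the following properties.
\begin{enumerate}
\item[(a)] If $w\ge c$ and $w_j=\lambda$, then $\psi(w)\le\psi(w[j\gets\nu])+u+1$.
\item[(b)] If the walk, while at shapes $\ge c$, takes coordinate $j$ from level $\mu$ to level $\nu$ using at least $u$ hops in direction $j$, then $\lambda>\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By definition, $\psi(c[j\gets\lambda])-\psi(c[j\gets\nu])<u$. Part (a) follows from \eqref{eq:sub}.

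For (b), consider a hop from $w\ge c$ to $w[j\gets\ell]$. By \eqref{eq:sub},
\[
\psi(c[j\gets w_j])-\psi(c[j\gets\ell])\ge\psi(w)-\psi(w[j\gets\ell])-1\ge1.
\]
Summing over the hops gives $\psi(c[j\gets\mu])-\psi(c[j\gets\nu])\ge u$. This rules out $\lambda\le\mu$.
\end{proof}

\paragraph{The Second Candidate.}
We define shapes $c^0,\dots,c^{d-1}$, starting from $c^0=a^0$. Let $e^i$ agree with $c^i$ on $j_1,\dots,j_i$ and with $a^i$ on the other coordinates. We maintain three invariants:
\[
\text{(I1)}\ \ c^i\le a^i,\qquad
\text{(I2)}\ \ \psi(c^i)=O(r_i),\qquad
\text{(I3)}\ \ \psi(e^i)\le\psi(a^i)+O(1).
\]
They hold for $i=0$. The constants may grow from one phase to the next, but there are fewer than $d$ phases.

To construct $c^i$, abbreviate $a=a^{i-1}$, $c=c^{i-1}$, $e=e^{i-1}$ and $m=m^i$. We have $c\le e\le a\le m$. By (I3) and \eqref{eq:sub},
\begin{equation}\label{eq:restore}
\psi(w)\le\psi(w\vee a)+O(1)\qquad\text{for all }w\ge e.
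\end{equation}

\emph{Step 1.} We find a shape $c'$ that agrees with $c$ outside $R_i$ and satisfies $c\le c'\le m$ and $\psi(c')=O(r_i)$. If $r_i\ge r_{i-1}/2$, we take $c'=c$.

Otherwise $r_i\le r_{i-1}/4$, and therefore $\psi(a)-\psi(m)>r_{i-1}/4$. The walk makes more than $r_{i-1}/12$ hops from $a$ to $m$. Let $j'_i$ be the least direction used by at least $v=\lceil r_{i-1}/(12d)\rceil$ of them. Let $j''_i$ be the least other element of $R_i$, which exists since $|R_i|\ge2$. Form $c''$ from $c$ as follows.
\begin{itemize}
\item In coordinate $j'_i$, take the level of $m$ rounded over $c$ with unit $v$. By (I2), the index has $O(1)$ possible values. By Lemma~\ref{lem:round}(b), the result exceeds the level of $a$.
\item In coordinate $j''_i$, take the level of $m$.
\item In each of the other $d-i-1$ free coordinates, take the level of $m$ rounded over $c$ with unit $r_i$. Each index has $O(r_{i-1}/r_i)$ possible values.
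\end{itemize}
Let $w$ be $c''$ with the last group of coordinates raised to their levels in $m$. Lemma~\ref{lem:round}(a) gives $\psi(c'')\le\psi(w)+O(r_i)$. Furthermore $w\ge e$ and $w\vee a\ge m[j'_i\gets a_{j'_i}]$. So \eqref{eq:restore} and Lemma~\ref{lem:walk} give $\psi(w)\le\psi(m)+O(1)$. Altogether $\psi(c'')=O(r_i)$.

Let $\rho_i$ be the least number in $\{1,2,4,\dots\}$ with $\psi(c'')\le\rho_i$. Obtain $c'$ from $c''$ by lowering coordinate $j''_i$ to the least level, not below its level in $c$, at which $\psi\le\rho_i$. Then $c'$ has the required properties. It can be computed without knowing the level of $m$ in coordinate $j''_i$.

\emph{Step 2.} Write $j=j_i$. Let $\lambda$ be $a^i_j$ rounded over $c'$ with unit $u_i$, and put $c^i=c'[j\gets\lambda]$. The index has $O(r_i/u_i)$ possible values. Invariants (I1) and (I2) are immediate.

To prove (I3), we first show that $\psi(e^i)\le\psi(e^i\vee e)+2$. The shape $e^i$ is at least $e$ in every coordinate except possibly $j$. If $g_i\ge1$, then Lemma~\ref{lem:round}(b) gives $\lambda>m_j\ge a_j$, so $e^i\vee e=e^i$. If $g_i=0$, then $u_i=1$, and Lemma~\ref{lem:round}(a) gives
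\[
\psi(e^i)\le\psi(e^i[j\gets a^i_j])+2\le\psi(e^i\vee e)+2.
\]
Next, \eqref{eq:restore} gives $\psi(e^i\vee e)\le\psi(e^i\vee a)+O(1)$. Finally $e^i\vee a\ge a^i[j\gets a_j]$, and $j$ is the pivot at $a^i$, so $\psi(e^i\vee a)\le\psi(a^i)+3d$. This proves (I3).

\paragraph{Counting the Containers.}
Let $U=u_1u_2\cdots u_{d-1}$, and define
\[
b(C)=\begin{cases}a^{d-1}&\text{if }U\le t^{d/2-1},\\ c^{d-1}&\text{otherwise.}\end{cases}
\]
Part (a) of Lemma~\ref{lem:container} follows from Lemma~\ref{lem:walk} and (I2).

For part (b), fix $x$. The \emph{signature} of a regular cell containing $x$ lists $r_i,u_i,j_i$ for every phase, and also $\rho_i,j'_i,j''_i$ where these are defined. The numbers $r_i,u_i,\rho_i$ are powers of two between $1$ and $2t$, so there are $O(\lg^{3d}t)$ signatures. The value $r_0$ depends only on $n$ and $K$. Fix a signature. We count the possible values of $b(C)$ by reconstructing it from $\psi_x$ and some further data, without knowing $L$.

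Suppose $U\le t^{d/2-1}$. The numbers $g_1,\dots,g_{d-1}$ determine the walk. Indeed, each pivot and the destination of each hop can be read off from $\psi_x$. The number $r_i$ identifies $m^i$. Phase $i$ ends at the first shape from $m^i$ onwards at which $j_i$ is the pivot and $g_i$ hops in direction $j_i$ have been made since $m^i$. As $g_i<2u_i$, there are at most $2^{d-1}U=O(t^{d/2-1})$ possibilities.

Suppose $U>t^{d/2-1}$. The rounding indices of Steps 1 and 2 determine $c^1,\dots,c^{d-1}$ in turn. The number of possible sequences of indices is
\[
O\left(\prod_{i=1}^{d-1}\Bigl(\frac{r_{i-1}}{r_i}\Bigr)^{d-i-1}\frac{r_i}{u_i}\right)
=O\left(\frac{r_0^{\,d-2}\,r_{d-1}}{U}\right)
=O\left(\frac{t^{d-2}}{U}\right)=O(t^{d/2-1}).
\]
Summing over the signatures completes the proof of Lemma~\ref{lem:container}.

\section{Skyline Algorithm}\label{sec:algorithm}

We now reduce an instance to much smaller ones. We describe the reduction first and analyze the recursion in Section~\ref{sec:time}.

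For a red $p$ and a blue $q$ with $p\prec q$, let $L_j<t$ be the number of leading digits shared by $p_j$ and $q_j$. The \emph{cell of the pair} is the cell of shape $L$ containing both points. Within it, the relation $p\prec q$ is visible in the next digit of each coordinate. The plan is to pass regular cells to their containers, to discard most irregular cells, and to handle the remaining ones by looking only at the next digits.

\paragraph{Discarding Cells.}
Fix a shape $y$ and a non-empty set $R$ of coordinates. The \emph{key} of a red point is a $d$-tuple of prefixes. Its $j$th entry has $y_j$ digits if $j\in R$, and $y_j+1$ digits otherwise. We label some of the distinct keys, using one round for each $j\in R$ in increasing order. In round $j$, group the keys that are still unlabeled by all their entries except the $j$th. In each group, give label $j$ to the key with the smallest $j$th entry.

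\begin{lemma}\label{lem:peel}
If a key remains unlabeled, then some key has the same entries outside $R$ and strictly smaller entries throughout $R$.
\end{lemma}

\begin{proof}
We prove the statement by induction on the rounds, with $R$ replaced by the coordinates processed so far. Before the first round the key itself qualifies. If a key survives round $j$, its group contains a key that is smaller in entry $j$, is equal elsewhere, and survived all earlier rounds. Apply the induction hypothesis to that key.
\end{proof}

We do this for all pairs $(y,R)$. A cell $C$ of shape $L$ is \emph{discarded} if there is a pair $(y,R)$, with $y\le L$ and $y$ agreeing with $L$ outside $R$, for which no red point of $C_y$ has a labeled key. Otherwise $C$ is \emph{kept}.

\begin{lemma}\label{lem:witness}
If a blue point $q$ has a witness, then it has a witness $p$ such that the cell of the pair $(p,q)$ is kept.
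\end{lemma}

\begin{proof}
Choose $p$ so that the shape $L$ of this cell has the least sum of levels. Suppose the cell is discarded because of $(y,R)$. Then the key of $p$ is unlabeled. Let $p'$ be a red point with the key provided by Lemma~\ref{lem:peel}.

For $j\notin R$, the first $L_j+1$ digits of $p'_j$ and $p_j$ agree. Hence $p'_j<q_j$, and these two numbers share exactly $L_j$ leading digits. For $j\in R$, the $y_j$-digit prefix of $p'_j$ is smaller than that of $p_j$, which equals that of $q_j$. Hence $p'_j<q_j$, and they share fewer than $L_j$ leading digits. So $p'$ is a witness that contradicts the choice of $p$.
\end{proof}

\begin{lemma}\label{lem:irregular}
The number of kept cells that are not regular is $O(t^{3d}n/\sigma^{d+1})$.
\end{lemma}

\begin{proof}
There are $t^d$ shapes $L$, and for each of them (R1)--(R4) comprise $O(t^{2d})$ individual requirements. Fix $L$ and one requirement. Cells of shape $L$ are disjoint and non-empty. It therefore suffices to show that the kept cells $C$ violating the requirement contain $O(\sigma^dn/K)$ points in total.

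(R1) is the one case where we count cells directly. Each violating cell has more than $K$ points, so there are at most $n/K$ of them.

(R2) Here $C$ lies in a cell of shape $y[j\gets y_j+1]$ with fewer than $|C_y|/K$ points. Every cell of shape $y$ splits into at most $\sigma$ cells of this finer shape. The total is at most $\sigma n/K$.

(R3) Fix a cell $D$ of shape $y\wedge z$. If a violating cell $C$ lies in $D$, then
\[
|C_y\cap C_z|=|C_{y\vee z}|<\frac{|C_y|\,|C_z|}{K|D|}.
\]
The right side sums to $|D|/K$ over all pairs of cells of shapes $y$ and $z$ inside $D$. Summing over $D$ gives at most $n/K$.

(R4) Fix the pair $(y,R)$. Since $C$ is kept, $C_y$ contains a red point whose key has some label $j\in R$. Put $E=C_{y[j\gets0]}$. The violation implies $|C_y|<|E|/K$. The keys of red points in $E$ agree on $R\setminus\{j\}$ and have at most $\sigma$ values in each entry outside $R$. They thus belong to at most $\sigma^{d-1}$ groups in round $j$, and at most $\sigma^{d-1}$ of them get label $j$. For fixed $j$ and $E$, the cells $C_y$ in question therefore contain at most $\sigma^{d-1}|E|/K$ points. Summing over $E$ and $j$ gives at most $d\sigma^{d-1}n/K$.
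\end{proof}

\paragraph{The Subinstances.}
We create two kinds of subinstances and rank-reduce each of them.
\begin{description}
\item[Container instances.] For each container $B$, take the union of the regular cells whose container is $B$. Each point represents itself.
\item[Digit instances.] For each kept irregular cell, of shape $L$, replace every point by the vector whose $j$th entry is digit $L_j+1$ of its $j$th coordinate. Merge equal vectors of equal color into one representative. At most $2\sigma^d$ points remain.
\end{description}

\begin{lemma}\label{lem:reduce}
There is a constant $\gamma$, depending only on $d$, with the following property. For every $t$ there are $n_0\ge2$ and $A=O(t^{d/2-1}\lg^{3d}t)$ such that for $n\ge n_0$:
\begin{enumerate}
\item[(a)] each subinstance has size at most $n^{\gamma/t}$;
\item[(b)] the subinstances have total size at most $An$;
\item[(c)] a blue point has a witness if and only if one of its representatives has a witness in its subinstance.
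\end{enumerate}
\end{lemma}

\begin{proof}
For $n\ge2^t$ we have $\sigma\le2n^{1/t}\le n^{2/t}$. Containers have $K^{O(1)}=\sigma^{O(1)}$ points by Lemma~\ref{lem:container}(a), and digit instances have at most $2\sigma^d$. This gives (a).

By Lemma~\ref{lem:container}(b), each point belongs to $O(t^{d/2-1}\lg^{3d}t)$ container instances. By Lemma~\ref{lem:irregular}, the digit instances have total size $O(t^{3d}n/\sigma)$, which is at most $n$ for large $n$. This gives (b).

In either kind of subinstance, $\prec$ between two representatives implies $\prec$ between the points they represent. Conversely, let $q$ have a witness, and take $p$ and the kept cell $C$ from Lemma~\ref{lem:witness}. If $C$ is regular, both points belong to the instance of its container. Otherwise their representatives in the digit instance of $C$ are related by $\prec$. This gives (c).
\end{proof}

\subsection{Running Time}\label{sec:time}

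We may assume $\varepsilon<1/2$. Put $\alpha=d/2-1+\varepsilon$ and $\theta=\gamma/t$. Choose $t$ so large that $\theta\le1/2$ and $A\le\theta^{-\alpha}$. This is possible because neither $\gamma$ nor the constant in the bound on $A$ depends on $t$. From now on $t$ is a constant.

We apply Lemma~\ref{lem:reduce} recursively, and solve instances smaller than $n_0$ by brute force. At depth $i$, the instances have size at most $n^{\theta^i}$ each and at most $\theta^{-\alpha i}n$ in total. Depth $i\ge1$ is reached only if $n^{\theta^{i-1}}\ge2$. Every depth that occurs therefore satisfies
\begin{equation}\label{eq:depth}
\theta^{-i}=O(\lg n).
\end{equation}

\paragraph{One Call.}
An instance of size $m\ge2$ is stored in $O(m\lg m)$ bits. We claim that a multitape Turing machine handles it in $O(m\lg^2m)$ steps, not counting the recursive calls.

There are $O(1)$ shapes and $O(1)$ pairs $(y,R)$. One sort per shape, followed by scans, attaches to every point the sizes of its cells. Each labeling round is a sort and a scan. A constant number of further sorts and scans tell each point which of its cells are kept.

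Each point can now test its cells for regularity and compute their containers from its own record. Every test on $\psi$ compares products of cell sizes and powers of $K$. These numbers have $O(\lg m)$ bits, and there are $O(1)$ tests, so schoolbook arithmetic takes $O(\lg^2m)$ steps per point.

Next we write one record for each membership of a point in a subinstance. A subinstance is named by its kind, its shape and its prefixes, so there are $O(m)$ records of $O(\lg m)$ bits. A constant number of sorts and scans merge duplicates, rank-reduce all subinstances, and produce a list linking blue points to their representatives.

The list and the subinstances are pushed on a stack tape. Each recursive call removes its input from the top of this tape and leaves its answer bits on a second stack. When all calls have returned, we combine their answers with the list by sorting and scanning. A call touches only its own part of the stacks, so the claim follows.

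\paragraph{Summing over the Calls.}
By \eqref{eq:depth}, a call at depth $i$ takes $O((\theta^i\lg n)^2)$ steps per point, also when it is solved by brute force. The total number of steps is
\[
O\Bigl(n\lg^2n\sum_i\theta^{(2-\alpha)i}\Bigr).
\]
For $d=5$ we have $\alpha<2$, so this is $O(n\lg^2n)$. For $d\ge6$ we have $\alpha>2$, so the last term dominates, and \eqref{eq:depth} gives $O(n\lg^\alpha n)$.

Lemma~\ref{lem:tm} divides these bounds by $\lg n$. The initial sorting and the writing of the input tape take $O(n\lg n)$ time. The time on the RAM is therefore $O(n\lg n)$ for $d=5$ and $O(n\lg^{d/2-2+\varepsilon}n)$ for $d\ge6$. Only one call per depth is active at a time, so the tapes hold $O(n\lg n)$ bits, which is $O(n)$ words. This proves Theorem~\ref{thm:main}.

\section{Dominance Graphs without Bicliques}\label{sec:graphs}

We finally adapt the reduction so that it retains almost all edges of a $K_{k,k}$-free dominance graph $G$. Two changes are needed.
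\begin{itemize}
\item In each labeling round, we label the $k$ smallest keys of every group, or all of them if there are fewer.
\item In each digit instance, we retain $k$ points for every color and digit vector, or all of them if there are fewer.
\end{itemize}
These changes multiply the bound on the total size of the digit instances by at most $k^2$. Parts (a) and (b) of Lemma~\ref{lem:reduce} thus remain valid, with larger $\gamma$ and $n_0$. The dominance graph of each subinstance is a subgraph of $G$, so it is again $K_{k,k}$-free.

Lemma~\ref{lem:peel} now provides $k$ distinct keys. Indeed, an unlabeled key has $k$ smaller keys in its group in the last round $j$. Applying the induction hypothesis to them gives $k$ keys with distinct $j$th entries.

\paragraph{Lost Edges.}
Consider an edge $(p,q)$ that appears in no subinstance. The cell $C$ of this pair is irregular, and there are two cases.

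If $C$ is discarded, the proof of Lemma~\ref{lem:witness} gives $k$ red points that depend only on $p$ and $C$. They are adjacent to every blue $q'$ for which the pair $(p,q')$ has cell $C$. Hence there are fewer than $k$ such $q'$, and we charge the edge to $(p,C)$.

If $C$ is kept, then some endpoint $x$ of the edge was left out of the digit instance. There are $k$ retained points with the color and digit vector of $x$. They are adjacent to every point that forms a pair with $x$ whose cell is $C$. Again there are fewer than $k$ such points, and we charge the edge to $(x,C)$.

A call of size $m$ therefore loses at most $kt^dm$ edges. An instance of size $m<n_0$ has $O(m)$ edges. Summing over the recursion and using \eqref{eq:depth}, the number of edges of $G$ is
\[
O\Bigl(n\sum_i\theta^{-\alpha i}\Bigr)=O(n\lg^{d/2-1+\varepsilon}n).
\]
This proves Theorem~\ref{thm:graphs}.

\paragraph{Tightness.}
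For every constant $D$ there are $n$ points and $n$ axis-parallel boxes in $\mathbb{R}^D$ whose incidence graph is $K_{2,2}$-free and has $\Omega(n(\lg n/\lg\lg n)^{D-1})$ edges~\cite{Chazelle}; see also~\cite{CH}. We may take the boxes to be open. Map the box $\prod_j(a_j,b_j)$ to the red point $(a_1,-b_1,\dots,a_D,-b_D)$, and the point $x$ to the blue point $(x_1,-x_1,\dots,x_D,-x_D)$. The incidence graph becomes a dominance graph in $\mathbb{R}^{2D}$. Hence the exponent $d/2-1$ in Theorem~\ref{thm:graphs} cannot be lowered for even $d$. For odd $d$, the two bounds differ by $1/2$ in the exponent.

\end{document}
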